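# Optimal Monte Carlo rates for Lévy-driven SDEs, via a Komlós–Major–Tusnády theorem for their solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of computing $\mathbb Ef(Y)$, where $Y$ solves a multidimensional Lévy-driven SDE with Lipschitz coefficient and $f$ is Lipschitz in the supremum norm. Known error bounds at runtime $\tau$ deteriorate to $\tau^{-1/6}$ as the Blumenthal–Getoor index $\beta$ approaches 2. We show that $\tau^{-1/2}$ is attainable, up to logarithms, for every square-integrable Lévy process. For $\beta<2$ we find the exact order: $\tau^{-1/2}$ without a Brownian part and $\tau^{-1/2}\log\tau$ with one. The main tool is a strong approximation theorem for SDEs, with an explicit coupling: replacing the jumps smaller than $h$ by a Brownian motion moves the solution by $O(h\log^3(1/h))$.

## 1. Introduction

### The problem

Let $X_t=bt+\Sigma W_t+L_t$ be a Lévy process in $\mathbb R^d$. Here $W$ is a standard Brownian motion and $L$ is a compensated jump martingale with Lévy measure $\nu$. Let $Y$ be the $\mathbb R^{d'}$-valued solution of
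$$Y_t=\int_0^t a(Y_{s-})\,dX_s,\qquad t\in[0,1].$$
Starting at 0 is no loss of generality. We assume only that, for some $K\ge1$,
$$a\text{ is }K\text{-Lipschitz},\qquad |a(0)|,\,|b|,\,|\Sigma|\le K,\qquad \int|x|^2\,\nu(dx)\le K^2 .$$
Put $\beta=\inf\{p>0:\int_{|x|<1}|x|^p\nu(dx)<\infty\}$. Let $\mathrm{Lip}(1)$ be the set of Borel functionals on $D[0,1]$ that are 1-Lipschitz for the supremum norm.

We use the real-number model of Dereich [8].

- Arithmetic, comparisons, uniform random numbers, values of $a$, and samples from $\nu$ conditioned on $\{|x|\ge h\}$ have unit cost.
- The quantities $\nu(|x|\ge h)$, $\int_{|x|\ge h}x\,\nu(dx)$ and $\int_{|x|<h}xx^T\nu(dx)$ are available.
- The functional $f$ can be evaluated at step functions, at cost $k$ for a function with $k$ pieces.

We also count the elementary functions, the normal distribution function $\Phi$ and its inverse as unit-cost operations. No other information about $\nu$ is used, apart from an upper bound on $\beta$. Define
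$$e(\tau)=\inf_{\hat S}\ \sup_{f\in \mathrm{Lip}(1)}\big(\mathbb E|\hat S(f)-\mathbb Ef(Y)|^2\big)^{1/2},$$
where the infimum is over all randomized algorithms whose expected runtime is at most $\tau$ for every $f\in\mathrm{Lip}(1)$.

Let $X^{[h]}$ be $X$ with its compensated jumps of size less than $h$ replaced by an independent Brownian motion of the same covariance [2]. Let $Y^{[h]}$ be the corresponding solution. Write $\mathcal W_2$ for the quadratic Wasserstein distance with respect to the supremum norm.

### Previous results

*Complexity.* Dereich and Heidenreich [9] obtained the exponent $1/2$ for $\beta\le1$. For $\beta>1$, under a uniform ellipticity condition on $\nu$, Dereich [8] proved
$$e(\tau)\le\tau^{-(4-\beta)/(6\beta)+o(1)},$$
with exponent $\beta/(6\beta-4)$ instead if $\Sigma\ne0$ and $\beta<4/3$. He noted that no lower bounds were known. To my knowledge these remain the best exponents for this problem. They are the benchmark in [14].

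Fomichov, González Cázares and Ivanovs [10] improved the complexity for functionals of a scalar Lévy process itself. For unit variance and jumps of size $h$, their implementable coupling has error about $h^{1/2}$. They point out that the optimal couplings of Komlós, Major and Tusnády (KMT) [13] and Zaitsev [16] are hardly suitable for computation.

For diffusions, [6] gives the upper bound $\tau^{-1/2}(\log\tau)^{3/2}$ and, in a related cost model, a lower bound that matches up to logarithms.

*Gaussian approximation.* The bounds for SDEs in [4, 8, 11, 17] couple the drivers on time blocks of one fixed length. For stable-like $\nu$, Theorem 3.1 of [8] gives $\mathcal W_2(Y,Y^{[h]})\lesssim h^{1-\beta/4}$ up to logarithms. For Euler schemes with $n$ non-Gaussian steps, [5] gives the path-space rate $n^{-1/5+\varepsilon}$. A related one-dimensional scheme attains $n^{-1/4+\varepsilon}$ [1].

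### New results

**Theorem 1 (complexity).** For all large $\tau$:

(a) $e(\tau)\le C\tau^{-1/2}(\log\tau)^{9/2}$, where $C=C(K,d,d')$.

(b) If $\beta<2$, then $e(\tau)\le C\tau^{-1/2}(1+|\Sigma|\log\tau)$.

(c) If $Y$ has a jump with positive probability, then $e(\tau)\ge c\,\tau^{-1/2}$.

(d) If $a(0)\Sigma\neq0$, then $e(\tau)\ge c\,\tau^{-1/2}\log\tau$.

The positive constants in (b)–(d) depend on the equation. The lower bounds hold even if only evaluations of $f$ are charged.

Thus, for $\beta<2$,
$$e(\tau)\asymp\begin{cases}\tau^{-1/2}&\text{if }\Sigma=0\text{ and }Y\text{ can jump},\\ \tau^{-1/2}\log\tau&\text{if }a(0)\Sigma\ne0.\end{cases}$$
The second line includes ordinary diffusions. For $\beta=2$ we determine the exponent but not the power of the logarithm.

**Theorem 2 (KMT for SDEs).** With $C=C(K,d,d')$:

(a) For $0<h\le1$, $\ \mathcal W_2(Y,Y^{[h]})\le Ch\log^3(e/h)$.

(b) Let $\nu=0$. Let $\xi_i$ be i.i.d. and centred, with $|\xi_i|\le K$ and covariance $\Sigma\Sigma^T$. Put $y_0=0$ and $y_{k+1}=y_k+a(y_k)(b/n+\xi_{k+1}/\sqrt n)$. Then for $n\ge2$,
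$$\mathcal W_2\big(Y,(y_{\lfloor nt\rfloor})_{t\le1}\big)\le Cn^{-1/2}\log^3n .$$

Neither part needs ellipticity or smoothness. Both rates are optimal up to the logarithm, already when $a$ is the identity matrix. In (a), suppose $\nu(h/4\le|x|<h/2)\ge1$. Then with probability at least $1-e^{-1}$, $X$ has a jump that no jump of $X^{[h]}$ matches to within $h/4$. In (b), the chain has jumps of order $n^{-1/2}$ while $Y$ is continuous.

### Method

A KMT coupling anticipates the future, so the usual Itô estimates cannot compare the two solutions. We interpolate between the solutions by one hybrid process for each dyadic scale. The noise terms of each hybrid have mean exactly zero, which is why Lipschitz continuity of $a$ suffices. To make the coupling computable, we condition on the jump sizes. Each Haar coefficient then becomes a sum with random signs, which we convert into an exact Gaussian in linear time.

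The dyadic scheme comes from [13]. Davie [7] used it for a different SDE problem, the approximation of Brownian iterated integrals. We also use multilevel Monte Carlo [12], randomized truncation [15], the log-determinant bound familiar from online regression, and Bakhvalov's random-sign method for lower bounds. Lemma 8 borrows from [3] the idea of locating exceptional Schauder coefficients first.

### Conventions

Matrices carry the Frobenius norm, and $\|\cdot\|_p$ is the $L^p$ norm, always with $p\ge2$. We write $\langle y\rangle=1+|y|$. For a process $U$, we write $U(I)$ for its increment over an interval $I$, $U^*_u$ for the supremum of $|U|$ up to time $u$, and $U^*$ for the supremum over the whole interval considered. Unless stated otherwise, $C$ depends only on $K,d,d'$, and $C_p$ also depends on $p$.

Call a Lévy process $N$ *tame* if its jumps are at most 1 and $\mathbb E|N_1|^2\le C$. Kunita's inequality then gives, for predictable $g$ and $t\le1$,
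$$\mathbb E\sup_{u\le t}\Big|\int_0^ug\,dN\Big|^p\le C_p\int_0^t\mathbb E|g_u|^p\,du.\tag{1}$$
All our integrands are left-continuous. Their integrals are limits in probability of Riemann sums, so they agree in any two filtrations in which they are defined.

## 2. From random signs to an exact Gaussian

For $0<t\le1$ let
$$T_t(u)=\sqrt{1+t^2}\;\Phi^{-1}\Big(\tfrac12\Phi(u-t)+\tfrac12\Phi(u+t)\Big).$$
If $g$ is standard normal and $\epsilon$ is an independent uniform sign, then $T_t(g+t\epsilon)\sim N(0,1+t^2)$.

**Lemma 3.** $|T_t(u)-u|\le Ct^3\langle u\rangle^2$.

*Proof.* Put $m=T_t(u)/\sqrt{1+t^2}$ and $v=u/\sqrt{1+t^2}$. Then $|m-u|\le t$ and $|v-u|\le t^2|u|/2$. This proves the claim when $t\langle u\rangle\ge1$.

Otherwise $m,v\in[u-t,u+t]$. On that interval $\varphi=\Phi'$ is comparable to $\varphi(u)$, and $|\varphi^{(i)}|\le C\langle u\rangle^i\varphi(u)$ for $i=1,2$. By Taylor's formula, both $\Phi(m)$ and $\Phi(v)$ equal
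$$\Phi(u)-\tfrac12t^2u\varphi(u)+O\big(t^3\langle u\rangle^2\varphi(u)\big).$$
The mean value theorem finishes the proof. ∎

**Lemma 4.** Let $x_1,\dots,x_n\in\mathbb R^d$ have norm at most $h$. Suppose they are either independent, or the points of a finite Poisson process in random order. Put $Q=\sum x_ix_i^T$ and $\bar Q=\mathbb EQ$. Let $H=\sum\epsilon_ix_i$, where the $\epsilon_i$ are independent uniform signs given $(x_i)$.

From $(x_i)$, $(\epsilon_i)$, $\bar Q$ and two auxiliary Gaussian vectors, one can compute in time $O(n+1)$ a vector $G$ whose conditional law given $(x_i)$ is exactly $N(0,\bar Q)$, and
$$\|G-H\|_p\le Chp\,\big(p+\log(1+h^{-2}\operatorname{tr}\bar Q)\big).$$

*Proof.* Condition on $(x_i)$ and discard any zero vectors. Put $Q_i=h^2\mathrm{Id}+\sum_{k\le i}x_kx_k^T$ and draw $S_0\sim N(0,Q_0)$. Define recursively
$$t_i=(x_i^TQ_{i-1}^{-1}x_i)^{1/2}\le1,\qquad g_i=\frac{x_i^TQ_{i-1}^{-1}S_{i-1}}{t_i},\qquad S_i=S_{i-1}+\frac{T_{t_i}(g_i+t_i\epsilon_i)-g_i}{t_i}\,x_i .$$
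Suppose $S_{i-1}\sim N(0,Q_{i-1})$. Then $g_i$ is standard normal and independent of $S_{i-1}-g_ix_i/t_i$. The recursion replaces $g_i$ by a normal variable of variance $1+t_i^2$. Hence $S_i\sim N(0,Q_i)$.

By Lemma 3,
$$|S_i-S_{i-1}-\epsilon_ix_i|\le Cht_i^2\langle g_i\rangle^2 .$$
Since $\det Q_i=(1+t_i^2)\det Q_{i-1}$, we have $\sum t_i^2\le2d\log(1+h^{-2}\operatorname{tr}Q)$. So the conditional $L^p$ norm of $S_n-H$ is at most
$$Chp\,\big(1+\log(1+h^{-2}\operatorname{tr}Q)\big).\tag{2}$$

To correct the covariance, draw an independent $G'\sim N(0,\bar Q)$ and set
$$G=2\bar Q(\bar Q+Q_n)^{-1}(S_n+G')-G'.$$
This reflects $G'$ about its conditional mean given $S_n+G'$, so $G\sim N(0,\bar Q)$. Moreover
$$G-S_n=(\bar Q-Q_n)(\bar Q+Q_n)^{-1}(S_n+G').$$
With $A=(\bar Q+h^2\mathrm{Id})^{-1/2}$, the conditional $L^p$ norm of this vector is at most
$$C\sqrt p\,\big|(\bar Q-Q_n)(\bar Q+Q_n)^{-1/2}\big|\le C\sqrt p\,\big(h+|(Q-\bar Q)A|\big).\tag{3}$$

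Now remove the conditioning. We have $|x_ix_i^TA|\le h$ and $\mathbb E\sum|x_ix_i^TA|^2\le h^2\operatorname{tr}(\bar QA^2)\le dh^2$. Bernstein's inequality gives $\|(Q-\bar Q)A\|_p\le Chp$. By Markov's inequality, the logarithm in (2) exceeds $\log(1+h^{-2}\operatorname{tr}\bar Q)+u$ with probability at most $e^{-u}$. Insert these bounds into (2) and (3). ∎

## 3. The dyadic coupling

Fix $h\le1$ and an integer $J\ge0$. Let $M$ be a process on $[0,\infty)$ of one of two types:

- **(P)** a compensated compound Poisson process with jumps at most $h$;
- **(R)** a centred random walk with i.i.d. steps of size at most $h/2$, taken at the positive multiples of $2^{-J}$.

Put $\Gamma=\operatorname{Cov}M_1$ and $\Lambda=\log(e/h)$. Assume
$$\operatorname{tr}\Gamma\le C,\qquad h^2\le C2^{-J},\qquad 2^{-J}\operatorname{tr}\Gamma\le Ch^2.\tag{4}$$
In particular $J\le C\Lambda$.

For $j\in\mathbb Z$ let $\mathcal D_j$ be the set of intervals $(i2^{-j},(i+1)2^{-j}]$ with $i\ge0$. Write $I_-,I_+$ for the left and right halves of $I$, and put $H_I=M(I_-)-M(I_+)$.

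We construct vectors $G_I$ for $I\in\mathcal D_j$, $j<J$, and increasing σ-fields $(\mathcal G_j)_{j\le J}$, with the following properties.

- **(C1)** For $I\in\mathcal D_j$, $M(I)$ is $\mathcal G_j$-measurable and $G_I$ is $\mathcal G_{j+1}$-measurable. Given $\mathcal G_j$, the $G_I$ with $I\in\mathcal D_j$ are independent $N(0,|I|\Gamma)$.
- **(C2)** The collections consisting of the increments of $M$ within $I$ and $(G_{I'})_{I'\subseteq I}$ are independent as $I$ ranges over $\mathcal D_j$.
- **(C3)** $\|G_I-H_I\|_p\le Chp\,(p+\Lambda+\log_+|I|)$.

*Type (P).* Give the jumps independent uniform labels. List the jump sizes $x_i$ in $I$ in the order of their labels. Put $\epsilon_i=1$ if the jump lies in $I_-$, and $\epsilon_i=-1$ otherwise. The compensators cancel, so $H_I=\sum\epsilon_ix_i$. Let $G_I$ be given by Lemma 4, with fresh auxiliary vectors.

Let $\mathcal G_j$ be generated by the lists of sizes and labels for all $I\in\mathcal D_j$, together with the auxiliary vectors of all longer intervals. Given $\mathcal G_j$, the signs at level $j$ are independent and uniform. This gives (C1)–(C3).

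*Type (R).* Let $\zeta_1,\dots,\zeta_{2n}$ be the steps in $I$. Draw uniform signs $\epsilon_i$ and put $x_i=\epsilon_i(\zeta_i-\zeta_{n+i})$. By exchangeability, the signs are independent of $((x_i),M(I))$. Lemma 4 yields a Gaussian vector that is independent of $M(I)$ and close to $H_I$.

Using fresh randomness, draw $G_I$ from the conditional law of that vector given $(M(I_-),M(I_+))$. Let $\mathcal G_j$ be generated by $(M(I))_{I\in\mathcal D_j}$ and the $G_{I'}$ of all longer intervals. Again (C1)–(C3) hold.

*The Brownian motion.* Since $M_{2^{i-1}}=(M_{2^i}+H_{(0,2^i]})/2$, we may define
$$Z^{(k)}=2^{-k}M_{2^k}+\sum_{i=1}^k2^{-i}G_{(0,2^i]}=M_1+\sum_{i=1}^k2^{-i}\big(G_{(0,2^i]}-H_{(0,2^i]}\big).$$
These vectors are $\mathcal G_0$-measurable. Their limit $Z^{(\infty)}=\sum_{i\ge1}2^{-i}G_{(0,2^i]}$ has law $N(0,\Gamma)$, and
$$\|Z^{(k)}-Z^{(\infty)}\|_p\le C2^{-k}hp\,(p+\Lambda+k).\tag{5}$$

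Put $B_0=0$ and $B_1=Z^{(\infty)}$. Refine by $B(I_\pm)=(B(I)\mp G_I)/2$ down to level $J$, and fill in independent Brownian bridges. By (C1) and Lévy's construction, $B$ is a Brownian motion on $[0,1]$ with covariance $\Gamma$. Each refinement gives
$$|B(I_\pm)-M(I_\pm)|\le\tfrac12|B(I)-M(I)|+\tfrac12|G_I-H_I|.$$
Therefore, for every dyadic $I\subseteq(0,1]$ of level at most $J$,
$$\|B(I)-M(I)\|_p\le Chp\,(p+\Lambda).\tag{6}$$

Let $\Theta_I$ be the bridge of $B$ over $I$, that is, $B$ minus its linear interpolation on $I$. It is a function of $(G_{I'})_{I'\subseteq I}$ and the bridges filled in within $I$. For $I\in\mathcal D_j$ these bridges are jointly independent of $\mathcal G_j$.

## 4. Two stability lemmas

Consider a time interval of length $\Delta\le1$ with a filtration. Call $S=N+A$ *admissible* if $N$ is a tame Lévy process in that filtration and $A$ is continuous and adapted, with total variation $|A|$ satisfying
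$$\mathbb E\exp(\lambda|A|/\sqrt\Delta)\le C_\lambda\quad\text{for every }\lambda>0 .$$

A Brownian bridge on $[0,\Delta]$ with bounded covariance parameter is admissible. Indeed, in its own filtration,
$$d\Theta_u=d\tilde W_u-\frac{\Theta_u}{\Delta-u}\,du$$
for a Brownian motion $\tilde W$. By Minkowski's inequality, the variation of the drift has $L^p$ norm at most $C\sqrt{p\Delta}$, so it has Gaussian tails.

**Lemma 5.** Let $S$ be admissible and $g$ left-continuous and adapted.

(i) $\|(\int g\,dS)^*\|_2\le C\sqrt\Delta\,\|g^*\|_4$.

(ii) If $D=R+\int g\,dS$, with $R$ adapted and càdlàg and $|g_u|\le KD^*_{u-}$, then $\|D^*\|_p\le C_p\|R^*\|_{2p}$.

*Proof.* Part (i) follows from (1) and Hölder's inequality.

For (ii), let $\sigma_n$ be the first time the variation of $A$ reaches $n/(2K)$, capped at the end of the interval. Then
$$D^*_{u\wedge\sigma_n}\le R^*+\Big(\int g\,dN\Big)^*_{u\wedge\sigma_n}+\frac12\sum_{i=1}^nD^*_{u\wedge\sigma_i}.$$
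Move the term $i=n$ to the left. After localization, (1) and Gronwall's lemma show that $d_n=\|D^*_{\sigma_n}\|_{2p}$ satisfies $d_n\le C_p(\|R^*\|_{2p}+\sum_{i<n}d_i)$. Hence $d_n\le(1+C_p)^n\|R^*\|_{2p}$. By Hölder's inequality,
$$\|D^*\|_p\le\sum_{n\ge1}d_n\,\mathbb P\big(|A|\ge (n-1)/(2K)\big)^{1/(2p)}.$$
These probabilities decay faster than any exponential. ∎

The next lemma reduces everything to tame drivers. Let $\Psi$ be a random map sending $y$ to a càdlàg path on $[0,1]$ started at $y$. Its *interlacing* is the following path, started at 0. Sample the jumps of $X$ of size at least 1. Between these jumps, follow independent copies of $\Psi$, each cut to the required length. At a jump $x$, move from the current point $y$ to $y+a(y)x$.

Deleting those jumps from $X$ leaves a tame process. Interlacing its solution map gives the law of $Y$.

**Lemma 6.** Suppose that for all $y,z$,
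$$\|\Psi(y)^*\|_2+\|\tilde\Psi(y)^*\|_2\le C\langle y\rangle,\qquad \|(\Psi(y)-\Psi(z))^*\|_2\le C|y-z|,$$
$$\|(\Psi(y)-\tilde\Psi(y))^*\|_2\le\eta\langle y\rangle .$$
Interlace both maps, using the same large jumps and independent copies of the pair $(\Psi,\tilde\Psi)$. Then the supremum distance between the two paths has $L^2$ norm at most $C\eta$.

*Proof.* Condition on the large jumps $x_1,\dots,x_n$ and their times. Let $\eta_i$ be the $L^2$ supremum distance over the first $i$ segments. Let $m_i$ be one plus the $L^2$ supremum norm of the second path over those segments. Then $m_1\le C$, $\eta_1\le\eta$, and
$$m_{i+1}\le C\langle x_i\rangle m_i,\qquad \eta_{i+1}\le C\langle x_i\rangle(\eta_i+\eta m_i).$$
So the final distance is at most $\eta\,C^{n+1}\prod_i\langle x_i\rangle$. The exponential formula for Poisson processes bounds its second moment by $C\eta^2$, because $\int_{|x|\ge1}\langle x\rangle^2\nu(dx)\le4K^2$. ∎

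## 5. The coupling keeps the solutions close

**Proposition 7.** Let $(M,B)$ be as in Section 3, and let $V$ be a tame Lévy process independent of that construction. Let $Y^M$ and $Y^B$ solve the equation from $y_0$ with drivers $V+M$ and $V+B$. Then
$$\|(Y^M-Y^B)^*\|_2\le Ch\Lambda^3\langle y_0\rangle .$$

*Proof.* Put $\delta=h\Lambda$. All intervals in this proof lie in $(0,1]$.

**Step 1: the hybrids.** Put $Z_{(0,1]}=B_1$. For each shorter $I$ of level at most $J$, use fresh randomness to draw $Z_I$ from the conditional law of $B(I)$ given $M(I)$. Put $e_I=M(I)-Z_I$. Then $Z_I\sim N(0,|I|\Gamma)$ is independent of $\Theta_I$. By (6), and by (4) with Bernstein's inequality,
$$\mathbb Ee_I=0,\qquad\|e_I\|_p\le Chp\,(p+\Lambda),\qquad\|e_I\|_p\le C_p\sqrt{|I|}.\tag{7}$$

For $0\le j\le J$, let $B^j$ have increment $Z_I$ and bridge $\Theta_I$ on each $I\in\mathcal D_j$. It is a Brownian motion. Define $Y^j$, started at $y_0$, as follows. On each $I=(s,t]\in\mathcal D_j$ it solves the equation driven by $V+B^j$. At time $t$ it makes the additional jump $a(Y^j_s)e_I$. Finally put $Y^{J+1}=Y^M$.

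The process $Y^0$ differs from $Y^B$ only by its last jump, which has $L^2$ norm at most $C\delta\langle y_0\rangle$. Since $J\le C\Lambda$, it suffices to prove
$$\|(Y^j-Y^{j+1})^*\|_2\le Ch\Lambda^2\langle y_0\rangle,\qquad0\le j\le J.\tag{8}$$

Fix $j$, put $\Delta=2^{-j}$, and let $I=(s,t]\in\mathcal D_j$. Let $U=U^y$ and $\tilde U=\tilde U^y$ be the paths on $[s,t]$ that $Y^j$ and $Y^{j+1}$ follow when started from $y$ at time $s$. By (C2), these pairs of random maps are independent for different $I$.

Taken separately, each path solves an ordinary Itô equation, with at most two extra centred jumps. So (1), (7) and Gronwall's lemma give
$$\mathbb E\sup|U^y-y|^p\le C_p\Delta\langle y\rangle^p,\qquad|\mathbb E(U^y_t-y)|\le C\Delta\langle y\rangle.\tag{9}$$
The same bounds hold for $\tilde U^y-y$. They also hold for $U^y-U^z-(y-z)$, with $|y-z|$ in place of $\langle y\rangle$. The Burkholder–Rosenthal inequality and the discrete Gronwall lemma then give
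$$\big\|\max_i\langle Y^{j+1}_{i\Delta}\rangle\big\|_4\le C\langle y_0\rangle.\tag{10}$$

In Steps 2 and 3 we find a decomposition
$$U^y-\tilde U^y=a(y)P+R^y,$$
where $P$ does not depend on $y$ and
$$P_t=0,\qquad\|P^*\|_p\le Chp\,(p+\Lambda),\qquad\|(R^y)^*\|_2\le C\delta\sqrt\Delta\,\langle y\rangle.\tag{11}$$

Granting (11), the mean of $R^y_t$ satisfies a better bound. Compute $\mathbb EU_t$ and $\mathbb E\tilde U_t$ separately, each in its own filtration. All martingale integrals have mean zero. So do the extra jumps, since each $e_{I'}$ is independent of the state at the start of $I'$. Only the drift of $V$ remains:
$$|\mathbb ER^y_t|=\Big|\mathbb E\int_s^t\big(a(U_u)-a(\tilde U_u)\big)\,\mathbb EV_1\,du\Big|\le C\delta\Delta\langle y\rangle.\tag{12}$$

**Step 2: proof of (11) for $j<J$.** Let $m$ be the midpoint of $I$. Write $e_\pm=e_{I_\pm}$ and
$$\rho=|e_I|+|e_-|+|e_+|+|G_I-H_I|.$$
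Then $\rho$ satisfies both norm bounds in (7).

Let $F$ be the increment of $B^j-B^{j+1}$ since time $s$. Both Brownian motions have the bridges $\Theta_{I_\pm}$ on the halves of $I$. So $F$ is linear on each half, with
$$F(I_\pm)=\tfrac12(Z_I\mp G_I)-Z_{I_\pm}=e_\pm-\tfrac12e_I\mp\tfrac12(G_I-H_I).$$
Its total variation is therefore at most $\rho$.

Use the filtration that knows $M(I_\pm)$, $G_I$, $Z_I$ and $Z_{I_\pm}$ at time $s$, and that reveals $V$ and $\Theta_{I_\pm}$ as time passes. The initial information is independent of $V$ and of the two bridges. On $I$, the driver $S=V+B^j$ is the sum of $V$, those bridges, and a piecewise linear function of variation at most $|Z_I|+|G_I|$. Hence $S$ is admissible. Both $U$ and $\tilde U$ are adapted, and $\rho$ is known at time $s$.

The difference $D=U-\tilde U$ satisfies
$$\begin{aligned}D_u={}&\int_s^u\big(a(U_-)-a(\tilde U_-)\big)dS+\int_s^ua(\tilde U)\,dF\\&-a(y)e_-1_{u\ge m}+\big(a(y)e_I-a(\tilde U_m)e_+\big)1_{u=t}.\end{aligned}$$
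Everything after the first integral is bounded by $C\rho\langle\tilde U^*\rangle$. Lemma 5(ii) and (9) give $\|D^*\|_4\le C\delta\langle y\rangle$.

Set
$$P_u=F_u-e_-1_{u\ge m}+(e_I-e_+)1_{u=t}.$$
Then $P^*\le2\rho$ and $P_t=M(I)-M(I_-)-M(I_+)=0$. The remainder is
$$R^y_u=\int_s^u\big(a(U_-)-a(\tilde U_-)\big)dS+\int_s^u\big(a(\tilde U)-a(y)\big)dF-\big(a(\tilde U_m)-a(y)\big)e_+1_{u=t}.$$
By Lemma 5(i), the first term satisfies the bound in (11). The other two are together at most $2K\rho\sup_{u<t}|\tilde U_u-y|$. Since $\rho$ is known at time $s$, for $u<t$ we have
$$\rho\,|\tilde U_u-y|\le\Big|\int_s^u\rho\,a(\tilde U_-)\,dS\Big|+C\rho^2\langle\tilde U^*\rangle .$$
By Lemma 5(i), the supremum of the right side has $L^2$ norm at most
$$C\big(\sqrt\Delta\,\|\rho\|_8+\|\rho\|_8^2\big)\langle y\rangle\le C\delta\sqrt\Delta\,\langle y\rangle .$$

**Step 3: proof of (11) for $j=J$.** Now $\tilde U$ is driven by $V+M$. Put
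$$P_u=(B^J_u-B^J_s)-(M_u-M_s)+e_I1_{u=t}.$$
Then $P_t=0$. Since $\Delta\operatorname{tr}\Gamma\le Ch^2$, the Doob and Bernstein inequalities give $\|P^*\|_p\le Chp$.

Compare each of $U$ and $\tilde U$ with the solution driven by $V$ alone. Gronwall's lemma gives
$$\|(U-\tilde U)^*\|_2\le C\sqrt{\Delta\operatorname{tr}\Gamma}\,\langle y\rangle\le Ch\langle y\rangle .$$
The remainder is
$$R^y=\int\big(a(U_-)-a(\tilde U_-)\big)dV+\int\big(a(U_-)-a(y)\big)dB^J-\int\big(a(\tilde U_-)-a(y)\big)dM .$$
Estimate the first integral in the filtration that knows everything except $V$ from the start. Estimate each of the others in its own filtration, using (9). Each has $L^2$ supremum norm at most $Ch\sqrt\Delta\langle y\rangle$.

**Step 4: summing over the blocks.** On the block starting at $i\Delta$, write $y=Y^j_{i\Delta}$, $z=Y^{j+1}_{i\Delta}$ and $E_i=y-z$. On that block,
$$Y^j-Y^{j+1}=E_i+a(z)P^i+N^i,\qquad N^i=\big[U^y-U^z-(y-z)\big]+R^z .$$
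Since $P^i$ vanishes at the end of the block, $E_{i+1}-E_i$ is the final value of $N^i$. Let $\mathbb E_i$ denote expectation given the earlier blocks. By (9), (11) and (12),
$$\mathbb E_i\sup|N^i|^2\le C\Delta\big(|E_i|+\delta\langle z\rangle\big)^2,\qquad|\mathbb E_i(E_{i+1}-E_i)|\le C\Delta\big(|E_i|+\delta\langle z\rangle\big).$$
Doob's inequality and (10) yield
$$\mathbb E\max_{i\le k}|E_i|^2\le C\Delta\sum_{i<k}\mathbb E|E_i|^2+C\delta^2\langle y_0\rangle^2 .$$
By Gronwall's lemma, $\mathbb E\max_i|E_i|^2\le C\delta^2\langle y_0\rangle^2$. The same bound then holds for $\sum_i\mathbb E\sup|N^i|^2$.

Finally, taking $p=j+4$ in (11),
$$\big\|\max_i(P^i)^*\big\|_4\le2^{j/p}\max_i\|(P^i)^*\|_p\le Ch\Lambda^2 .$$
Together with (10) and Hölder's inequality, this proves (8). ∎

**Proof of Theorem 2.** (a) Let $0<\eta<h$. Let $M$ consist of the compensated jumps with size in $[\eta,h)$, and choose $2^{-J}\in(h^2/2,h^2]$. Let $V$ be $X^{[\eta]}-M$ with the jumps of size at least 1 deleted. Proposition 7 and Lemma 6 give $\mathcal W_2(Y^{[\eta]},Y^{[h]})\le Ch\Lambda^3$, uniformly in $\eta$. The usual Gronwall estimate gives
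$$\mathcal W_2(Y,Y^{[\eta]})^2\le C\int_{|x|<\eta}|x|^2\nu(dx),$$
which tends to 0 with $\eta$.

(b) We may assume $n\ge4K^2$. Choose $2^J\in[n,2n)$ and speed up time by the factor $2^J/n$. Apply Proposition 7 with type (R), steps $\xi_i/\sqrt n$, $h=2K/\sqrt n$ and $V_t=2^Jbt/n$.

It remains to compare $Y^M$ with the Euler chain. One step of the two from $y$ differs by $O(n^{-3/2}\langle y\rangle)$, with mean $O(n^{-2}\langle y\rangle)$. Between steps, $Y^M$ moves by $O(n^{-1}\langle y\rangle)$. Summing as in Step 4 gives a total difference of $O(1/n)$. ∎

## 6. The algorithm: proof of Theorem 1(a) and (b)

We first remove the factor $\sqrt{\log}$ that a uniform grid loses when approximating Brownian motion.

**Lemma 8.** There are step functions $W^\ell$, $\ell\ge0$, each a function of $W$, with
$$\|(W-W^\ell)^*\|_p\le C_p2^{-\ell/2}.$$
One can jointly sample $W^\ell$, $W^{\ell-1}$ (if $\ell\ge1$), and the values of $W$ at all multiples of $2^{-\ell}$ and at $n$ further given ordered times, in expected time $O(2^\ell+(\ell+1)n)$.

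*Proof.* Work coordinatewise, with the Schauder expansion $W_t=tW_1+\sum_Ig_Is_I(t)$. The $g_I$ are independent standard normals, and $s_I$ is a tent of height $2^{-j/2-1}$ on $I\in\mathcal D_j$.

Keep the linear term, all terms with $j<\ell$, and those terms with $\ell\le j<2\ell$ for which $|g_I|>2^{(j-\ell)/4}$. The omitted terms with $j<2\ell$ sum to at most $C2^{-\ell/2}$. The terms with $j\ge2\ell$ have $L^p$ supremum norm at most $C_p2^{-\ell}\sqrt{\ell+1}$. Let $W^\ell$ be the kept sum, rounded to the nearest multiple of $2^{-\ell/2}$ and made right-continuous.

By Gaussian tail bounds, the kept intervals and their ancestors number $O(2^\ell)$ in expectation, and the kept sum has expected variation $O(2^{\ell/2})$. So $W^\ell$ has $O(2^\ell)$ pieces in expectation. The terms kept for $\ell-1$ are among those kept for $\ell$.

To sample, locate the large coefficients at each level by geometric waiting times, and draw their values by inversion. A further value of $W$ needs at most $2\ell$ coefficients and one Brownian bridge value. Draw these from their conditional laws when first needed. ∎

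### The levels

Until the final assembly, delete the jumps of size at least 1 from $X$. For (a), put $q=2$ and $c_\ell=(\ell+1)2^\ell$. For (b), fix $q\in(\max(\beta,1),2)$, put $c_\ell=2^\ell$, and let constants depend on $q$ and $\nu$. Set
$$h_\ell=2^{-\ell/q},\qquad\lambda_\ell=\nu(|x|\ge h_\ell),\qquad v_\ell=|\Sigma|2^{-\ell/2}+h_\ell(\ell+1)^3 .$$
Then
$$\int_{|x|<h_\ell}|x|^2d\nu\le C2^\ell h_\ell^2,\qquad\int_{|x|\ge h_\ell}|x|\,d\nu\le C2^\ell h_\ell,\qquad(\ell+1)\lambda_\ell\le Cc_\ell.\tag{13}$$
These follow from $\int|x|^qd\nu<\infty$. In case (b), the last bound uses the moment of some order in $(\beta,q)$.

Let $S$ be a driver with finitely many jumps. Take as grid the multiples of $2^{-\ell}$ and the jump times of $S$. Let $\iota(t)$ be the last grid point not after $t$. Let $\hat Y$ be the piecewise constant Euler scheme on this grid, started at $y$. Define the step function
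$$\mathcal E_\ell(S)_t=\hat Y_t+a(\hat Y_t)\Sigma\,(W^\ell_t-W_{\iota(t)}).$$

The interpolation $\bar Y_t=\hat Y_t+a(\hat Y_t)(S_t-S_{\iota(t)})$ satisfies $d\bar Y=a(\hat Y_-)dS$ and $\hat Y_t=\bar Y_{\iota(t)}$. If $S$ is admissible, Lemma 5(ii) shows that $\hat Y$ has linear growth in $y$ and is Lipschitz in $y$, in every $L^p$ supremum norm. The same then holds for $\mathcal E_\ell(S)$, because $\sup_t|W^\ell_t-W_{\iota(t)}|$ has bounded moments.

Now take $S=X^{[h_\ell]}$. Between grid points, $S$ is Brownian with drift. By (13),
$$\|S_t-S_{\iota(t)}\|_4\le C(|\Sigma|2^{-\ell/2}+h_\ell)\quad\text{for each }t.$$
Gronwall's lemma gives $\|(Y^{[h_\ell]}-\bar Y)^*\|_2\le Cv_\ell\langle y\rangle$.

The difference $\bar Y_t-\mathcal E_\ell(S)_t$ is $a(\hat Y_t)$ times the sum of two terms. One is $\Sigma(W_t-W^\ell_t)$, which Lemma 8 controls. The other is the increment since $\iota(t)$ of the drift and of the Gaussian substitute for the small jumps. By (13) and the Brownian modulus of continuity, its $L^4$ supremum norm is at most $Ch_\ell\sqrt{\ell+1}$. Hence
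$$\big\|\big(Y^{[h_\ell]}-\mathcal E_\ell(X^{[h_\ell]})\big)^*\big\|_2\le Cv_\ell\langle y\rangle.\tag{14}$$

### Coupling consecutive levels

For $\ell\ge1$ write $X^{[h_\ell]}=V+M$, where $M$ consists of the compensated jumps with size in $[h_\ell,h_{\ell-1})$. By (13), condition (4) holds with $h=h_{\ell-1}$ and $J=\ell$. With $B$ from Section 3, the pair $(V+B,W)$ has the law of $(X^{[h_{\ell-1}]},W)$.

The only part of $B$ that needs infinite work is its endpoint $Z^{(\infty)}$. So put $B^{(k)}_t=\Theta_{(0,1]}(t)+tZ^{(k)}$, and define the following random maps of the starting point:
$$\Psi_{\ell,-1}=\mathcal E_\ell(V+M),\qquad\Psi_{\ell,k}=\mathcal E_{\ell-1}(V+B^{(k)})\quad(0\le k\le\infty).$$
By Proposition 7 and (14), the maps $\Psi_{\ell,-1}$ and $\Psi_{\ell,\infty}$ differ by at most $Cv_\ell\langle y\rangle$ in $L^2$ supremum norm.

Each $Z^{(k)}$ is the sum of a Gaussian vector of bounded variance and an average of copies of $M_1$. Its exponential moments are therefore bounded uniformly in $k$. So the drivers $V+B^{(k)}$ are uniformly admissible in the filtration that knows $\mathcal G_0$ at time 0. They share the same grid, and they differ from $V+B$ by $t(Z^{(k)}-Z^{(\infty)})$.

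Lemma 5(ii), Hölder's inequality and (5) now bound the distance between $\Psi_{\ell,k}$ and $\Psi_{\ell,\infty}$ by $C(k+1)2^{-k}v_\ell\langle y\rangle$. Let $\mathcal Y_{\ell,k}$ be the interlacing of $\Psi_{\ell,k}$. By Lemma 6, $\mathcal Y_{\ell,k}\to\mathcal Y_{\ell,\infty}$ in $L^2$ supremum norm, and
$$\|(\mathcal Y_{\ell,k-1}-\mathcal Y_{\ell,k})^*\|_2\le C(k+1)2^{-k}v_\ell\qquad(k\ge0).\tag{15}$$

The pair in (15) can be sampled in expected time $O(2^kc_\ell)$:

- Generate the jumps of $M$ on $(0,2^k]$ by thinning samples from $\nu$ on $\{|x|\ge h_\ell\}$, with independent uniform times. The order of generation serves as the label order.
- By Lemma 4, computing $Z^{(0)},\dots,Z^{(k)}$ costs $O(1+k+2^k\lambda_\ell)$.
- Each jump in $(0,1]$ lies in $\ell$ of the intervals used to build the bridge of $B$. So those $G_I$ cost $O(2^\ell+\ell\lambda_\ell)$.
- Sorting the jumps in $(0,1]$, sampling $V$ and the Brownian values, running the schemes and evaluating $f$ cost $O(c_\ell)$.

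Interlacing multiplies the expected cost by at most a constant.

### The estimator

Let $\mu_\ell$ be the expectation of $f$ at the interlacing of $\mathcal E_\ell(X^{[h_\ell]})$. By Theorem 2(a), (14) and Lemma 6,
$$|\mu_\ell-\mathbb Ef(Y)|\le Cv_\ell .$$

Let $\Xi_0$ be the value of $f$ at a level-0 path. For $\ell\ge1$, draw $\kappa\ge0$ with probabilities $\pi_k$ proportional to $2^{-3k/2}$, and put
$$\Xi_\ell=\frac{f(\mathcal Y_{\ell,\kappa-1})-f(\mathcal Y_{\ell,\kappa})}{\pi_\kappa}.$$
The sum over $k$ telescopes, so $\mathbb E\Xi_\ell=\mu_\ell-\mu_{\ell-1}$. Since $\sum_k(k+1)^24^{-k}/\pi_k<\infty$, (15) gives $\operatorname{Var}\Xi_\ell\le Cv_\ell^2$. Since $\sum_k2^k\pi_k<\infty$, the expected cost of $\Xi_\ell$ is at most $Cc_\ell$. Both bounds also hold for $\ell=0$.

Let $L$ be the largest integer with $c_L\le\tau$, and put
$$A=\sum_{\ell=0}^Lv_\ell\sqrt{c_\ell},\qquad n_\ell=\Big\lceil\frac{\tau v_\ell}{A\sqrt{c_\ell}}\Big\rceil .$$
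Average $n_\ell$ independent copies of $\Xi_\ell$ at each level, and add the averages. The expected cost is $O(\tau)$ and the variance is at most $CA^2/\tau$. Since $c_L\ge\tau/4$, the bias is at most $Cv_L\le CA/\sqrt\tau$.

In case (a), $A\le CL^{9/2}$. In case (b), $A\le C(1+|\Sigma|L)$, because $q<2$. Rescaling $\tau$ by a constant proves both claims. ∎

If $\Sigma=0$ and $\beta<2$, then $\sum_\ell v_\ell\sqrt{c_\ell}<\infty$. Drawing $\ell$ with probability proportional to $v_\ell/\sqrt{c_\ell}$ and reweighting then gives an *unbiased* estimator of $\mathbb Ef(Y)$ with finite variance and finite expected runtime.

## 7. Lower bounds: proof of Theorem 1(c) and (d)

Constants may now depend on the equation. Fix any algorithm whose expected evaluation cost is at most $\tau$.

Let $(w_i)$ be finitely many functionals such that $f_s=\sum_i s_iw_i$ is 8-Lipschitz for every choice of signs $s_i$. Run the algorithm on $f_s/8$ with independent uniform signs. Call $i$ *exposed* if $w_i(x)\ne0$ at some queried path $x$.

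Changing unexposed signs does not change the run. So, given the run and the exposed signs, the other signs are still independent and uniform. The worst-case mean squared error is therefore at least
$$\frac1{64}\sum_i\mathbb P(i\text{ is not exposed})\,\big(\mathbb Ew_i(Y)\big)^2.\tag{16}$$

### Proof of (c)

Every jump of a càdlàg path is strictly the largest jump in some rational interval around it. Hence there is a fixed interval $I$ on which the gap $\gamma$ between the largest and second largest jump sizes of $Y$ has $\mathbb E\gamma>0$. On $\{\gamma>0\}$, let $T$ be the time of the largest jump in $I$.

The finite measure $\mathbb E[\gamma;\,T\in\cdot\,]$ has no atoms, since $X$ has no fixed jump times. Split $I$ into $n=\lceil2\tau\rceil$ intervals $I_i$ of equal measure. Put
$$w_i(x)=\Big(\sup_{t\in I_i}|x_t-x_{t-}|-\sup_{t\in I\setminus I_i}|x_t-x_{t-}|\Big)_+ .$$
Each $w_i$ is 4-Lipschitz, and at most one is nonzero at any path. So $f_s$ is 8-Lipschitz, and each query exposes at most one index. Also $\mathbb Ew_i(Y)\ge\mathbb E\gamma/n$. By (16), the mean squared error is at least $c(n-\tau)/n^2\ge c'/\tau$. ∎

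### Proof of (d)

We hide independent signs at about $\log\tau$ scales, in such a way that seeing scale $2^{-\ell}$ requires a path with about $4^\ell$ pieces.

**Step 1: anticoncentration.** Choose a unit vector $v$ and $r_0>0$ such that $|\Sigma^Ta(y)^Tv|\ge c$ for $|y|\le r_0$. For the solution started at such a $y$, we have $\|Y_s-y-a(y)X_s\|_2\le Cs$. The variable $v^Ta(y)X_s$ has an independent Gaussian component of variance at least $c^2s$. Hence, for all $z$, all $u>0$ and $0<s\le1$,
$$\mathbb P_y(|Y_s-z|\le u)\le C\big(u/\sqrt s+s^2/u^2\big).\tag{17}$$
Choose $t_0>0$ such that $\Omega_0=\{Y^*_{t_0}\le r_0\}$ has probability at least $3/4$.

**Step 2: a Lipschitz test for roughness.** Fix a small $\theta\in(0,t_0/4]$. By (17), for large $n$, an increment over time $1/n$ started in $\{|y|\le r_0\}$ exceeds $\theta n^{-1/2}$ with probability at least $1/2$.

Let $q_n(x)$ be the $\lceil\theta n\rceil$-th largest of the numbers $|x_{i/n}-x_{(i-1)/n}|$, $1\le i\le n$. By Azuma's inequality,
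$$\mathbb P\big(\Omega_0\cap\{q_n(Y)<\theta n^{-1/2}\}\big)\le e^{-cn}$$
for large $n$. For a large fixed $n_0$, define
$$r(x)=\sup_{n\ge n_0}\big(\theta n^{-1/2}-q_n(x)\big)_+ .$$
This functional is Borel and 2-Lipschitz. The event $\Omega_1=\Omega_0\cap\{r(Y)=0\}$ has probability at least $1/2$.

If $x$ is a step function with $k$ pieces, then $q_n(x)=0$ whenever $\theta n\ge k$. Therefore
$$r(x)\ge ck^{-1/2}.\tag{18}$$

**Step 3: many cells of small mass.** Put $\rho=\tau^{-1/8}$ and $\Pi x=(x_\rho,x_{2\rho},\dots,x_{48\rho})$. Tile $\mathbb R^{48d'}$ by cubes $Q$ of side $\rho$. Apply (17) with $s=\rho$ and $u=\rho^{5/6}$, together with the Markov property. For large $\tau$ this gives
$$\mathbb P(\Omega_1\cap\{\Pi Y\in Q\})\le(C\rho^{1/3})^{48}\le C'\tau^{-2}.$$

Put $\phi_Q(z)=\rho^{-1}\operatorname{dist}_\infty(z,Q^c)$ and $p_Q=\mathbb E[\phi_Q(\Pi Y);\Omega_1]$. Averaging over translations of the tiling shows that some translate has $\sum_Qp_Q\ge c_1>0$, with $c_1$ independent of $\tau$. Each $p_Q$ is $O(\tau^{-2})$. So for any $m\le\tau$ we can greedily form $m$ disjoint classes of cubes, each with total $p_Q$ at least $c_1/(2m)$.

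**Step 4: the test functionals.** Let $\ell$ range over the $L\asymp\log\tau$ integers with $\rho^2\le2^{-\ell}\le\rho$. For a constant $A$ chosen below, put
$$m_\ell=\lceil A\tau4^{-\ell}/L\rceil .$$
For large $\tau$ we have $m_\ell\le2A\tau4^{-\ell}/L\le\tau$. At level $\ell$, form $m_\ell$ classes as in Step 3. Let $\phi_{\ell,i}$ be the sum of the $\phi_Q$ over the $i$-th class. Define
$$w_{\ell,i}(x)=\chi_\ell(r(x))\,\phi_{\ell,i}(\Pi x),\qquad\chi_\ell(u)=\min\{2^{-\ell},(2^{1-\ell}-u)_+\}.$$

The functions $\chi_\ell$ vary on non-overlapping intervals, so $\sum_\ell|\chi_\ell(u)-\chi_\ell(u')|\le|u-u'|$. Each sum $\sum_is_{\ell,i}\phi_{\ell,i}$ is bounded by 1 and is $(2/\rho)$-Lipschitz. Hence $f_s$ has Lipschitz constant at most
$$2+\frac2\rho\sum_\ell2^{-\ell}\le6 .$$
Since $r(Y)=0$ on $\Omega_1$,
$$\mathbb Ew_{\ell,i}(Y)\ge\frac{c_12^{-\ell}}{2m_\ell}\ge\frac{c_1L\,2^\ell}{4A\tau}.$$

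A query with $k$ pieces exposes at most one index at each level. By (18), it does so only at levels with $4^\ell\le Ck$. Let $N_\ell$ be the expected number of exposed indices at level $\ell$. Summing a geometric series for each query gives
$$\sum_\ell4^\ell N_\ell\le C_1\tau,$$
where $C_1$ does not depend on $A$.

Take $A=2C_1$. Since $\sum_\ell4^\ell m_\ell\ge A\tau$, the bound (16) is at least
$$c\,\frac{L^2}{\tau^2}\sum_\ell4^\ell(m_\ell-N_\ell)\ge c\,C_1\frac{L^2}{\tau}.$$
As $L\asymp\log\tau$, this proves (d). ∎
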